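\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\bC{{\mathbb C}}
\def\bR{{\mathbb R}}
\def\bT{{\mathbb T}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\Tr{{\rm Tr}\,}
\def\<{\langle}
\def\>{\rangle}
\def\1{{\bf 1}}
\def\ffi{\varphi}
\def\eps{\varepsilon}

\begin{document}

\title[Composite hypotheses and polynomial hulls]
{Error exponents of composite quantum \\ hypothesis testing and polynomial hulls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two compact sets of $d\times d$ density matrices are to be distinguished from
many copies of an unknown member. We give exact single-copy formulas for the
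optimal error exponents. A pair of exponents can be exceeded if and only if no
connected component of a hyperplane section of a certain polynomial hull in
$M_d(\bC)$ meets both sets. This determines the Chernoff, Hoeffding and Stein
exponents, and a second hull determines the strong converse exponent. For
invertible alternatives the Stein exponent is an infimum over analytic discs
and has the strong converse property. It is evaluated to second order for one
qubit state against two non-commuting ones.
\end{abstract}

\maketitle

\section*{Introduction}

The first order asymptotics of testing one quantum state $\rho$ against
another state $\sigma$ is well understood. The Stein exponent is the relative
entropy \cite{HP,ON}, the Chernoff and Hoeffding exponents are obtained from
$\Tr\rho^s\sigma^{1-s}$ \cite{Au,Ha2,Na,NS1}, and the strong converse exponent
is obtained from the sandwiched R\'enyi divergences \cite{MO}. These are
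single-copy formulas: they are stated in $M_d(\bC)$ and contain no limit in
the number of copies.

In the composite problem the unknown state belongs to one of two sets $\cR$
and $\cS$. For commuting matrices the Stein, Chernoff and Hoeffding exponents
are those of the worst pair in $\cR\times\cS$. The same is true of the Stein
exponent whenever $\cS$ is a single state \cite{BD,Ha1}. Audenaert and Mosonyi
\cite{AM} conjectured such a rule for the quantum Chernoff exponent, but
Mosonyi, Szil\'agyi and Weiner \cite{MSW} showed that it fails for all three
exponents. Berta, Brand\~ao and Hirche \cite{BBH} expressed the composite Stein
exponent as a regularized relative entropy, and further regularized formulas
were given in \cite{FH,La}. Single-copy bounds were derived from matrix
geometric means in \cite{FMVW,MSW}. To our knowledge, the problem of finding
exact single-copy formulas has remained open, even for one qubit state against
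two.

Our starting point is the way in which Akiho, Hiai and Petz \cite{AHP} compare
a tensor power of $M_d(\bC)$ with its gauge-invariant part. The relative
commutant has blocks of only polynomial size, so that factors depending on
these sizes do not affect entropy densities or testing exponents. (Earlier
uses of polynomial growth in testing are in \cite{Ha1,HP}.) When the gauge
group is $U(d)$, all of our hypotheses lie in this commutant, which is also the
space of homogeneous polynomials on $M_d(\bC)$. Applying their principle twice,
we turn the testing problem into a problem of polynomial approximation, and the
latter is solved by methods of several complex variables.

Our first goal is to determine the whole region of error exponents for
arbitrary compact $\cR$ and $\cS$ (Theorem \ref{T-2.1}). Our second goal is to
obtain formulas for the strong converse exponent and the Stein exponent
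(Theorems \ref{T-3.1} and \ref{T-3.3}). The formulas are variational, but they
can be used for computation. In Theorem \ref{T-4.2} we find a qubit example,
with a small parameter $\lambda$, whose Stein exponent is
$$
\log2+\Bigl(\frac12-\frac{\log2}{\pi}\Bigr)\lambda^2+o(\lambda^2).
$$
Both the worst pair and the geometric means give the coefficient $1/2$ there.

\section{Tests and homogeneous polynomials}

Throughout, $\cR$ and $\cS$ are non-empty compact sets of density matrices in
$M_d:=M_d(\bC)$. A {\it test} is an element $T$ of $\cF_n:=M_d^{\otimes n}$
with $0\le T\le\1$, and its error probabilities are
$$
\alpha_n(T):=\max_{\rho\in\cR}\Tr\rho^{\otimes n}(\1-T),\qquad
\beta_n(T):=\max_{\sigma\in\cS}\Tr\sigma^{\otimes n}T.
$$
Compactness is no restriction, since taking closures does not change the
errors. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm and $B$ for the
closed unit ball of $M_d$ in the trace norm. Put $\ell(Z):=\Tr Z$,
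$H:=\{Z\in M_d:\ell(Z)=1\}$ and
\begin{equation}\label{F-1.1}
\begin{aligned}
K_0&:=\{Y\rho^{1/2}:\rho\in\cR,\ Y\in M_d,\ \|Y\|_2\le1\},\\
K_1&:=\{\sigma^{1/2}Y:\sigma\in\cS,\ Y\in M_d,\ \|Y\|_2\le1\}.
\end{aligned}
\end{equation}
Note that the square roots stand on opposite sides. We have
$\cR\subset K_0\cap H$, $\cS\subset K_1\cap H$ and $K_0\cup K_1\subset B$.

Let $K$ be a compact subset of a finite-dimensional complex vector space $V$,
and write $\|f\|_K:=\max_K|f|$. The {\it polynomial hull} of $K$ is
$$
\widehat K:=\{Z\in V:|P(Z)|\le\|P\|_K\mbox{ for all holomorphic polynomials }P\}.
$$
An {\it analytic disc} in $V$ is a $V$-valued map holomorphic near the closed
unit disc. Integrals over the unit circle $\bT$ refer to the normalized arc
length. We use the following classical results.
\begin{itemize}
\item[(A)] $\widehat K$ has a basis of pseudoconvex open neighborhoods, and
$\max_{\widehat K}v=\max_Kv$ for every plurisubharmonic function $v$ on $V$
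(\cite[\S\S2.7, 4.3]{Ho}).
\item[(B)] A holomorphic function on the intersection of a pseudoconvex open
set $\Omega$ with an affine complex hyperplane extends holomorphically to
$\Omega$ (\cite[\S7.4]{Ho}).
\item[(C)] If $L\subset\widehat K$ is compact and $f$ is holomorphic near $L$,
then $\max_L|f|$ is attained on $L\cap K$ or on the boundary of $L$ relative to
$\widehat K$ (Rossi's local maximum principle \cite{Ro}, \cite[\S2.1]{St}).
\item[(D)] If $\psi:V\to[-\infty,\infty)$ is upper semicontinuous, then its
largest plurisubharmonic minorant (possibly $\equiv-\infty$) is
$Z\mapsto\inf_g\int_\bT\psi\circ g$, where $g$ runs over the analytic discs
with $g(0)=Z$ (Poletsky \cite{Po}).
\end{itemize}

Suppose that $K$ is {\it balanced}, i.e., $\zeta K\subset K$ for $|\zeta|\le1$.
The homogeneous extremal function of Siciak \cite{Si} is
$$
h_K(Z):=\sup\{|P(Z)|^{1/n}:P\mbox{ is homogeneous of degree }n\ge1,\
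\|P\|_K\le1\}.
$$
If $h_K(Z)\le1$, then Cauchy's estimate gives $|P(Z)|\le(\deg P+1)\|P\|_K$ for
every polynomial $P$. Applying this to the powers of $P$ we get
$Z\in\widehat K$. Hence
\begin{equation}\label{F-1.2}
\widehat{tK}=t\widehat K=\{Z:h_K(Z)\le t\},\qquad t>0.
\end{equation}
The next well known fact describes the hull without reference to polynomials.

\begin{lemma}\label{L-1.1}
Let $q:V\to[0,\infty)$ be continuous, with $q(\zeta Z)=|\zeta|q(Z)$ and
$q(Z)>0$ for $Z\ne0$. If $K=\{q\le1\}$, then $\log h_K$ is the largest
plurisubharmonic minorant of $\log q$, and
$$
\log h_K(Z)=\inf\biggl\{\int_\bT\log q\circ g:
g\mbox{ is an analytic disc},\ g(0)=Z\biggr\}.
$$
\end{lemma}

\begin{proof}
Let $v(Z)$ denote the infimum. By (D) it is the largest plurisubharmonic
minorant of $\log q$, and clearly $v(\zeta Z)=v(Z)+\log|\zeta|$. Since $v\le0$
on $K$, we have $v\le0$ on $\widehat K$ by (A), so $v\le\log h_K$. Conversely,
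each $P$ in the definition of $h_K$ satisfies $\frac1n\log|P|\le\log q$ and
therefore $\frac1n\log|P|\le v$.
\end{proof}

Let $\cA_n$ be the fixed point subalgebra of $\cF_n$ under conjugation by
$U^{\otimes n}$, $U\in U(d)$. As in \cite[\S2]{AHP}, its relative commutant has
the form
\begin{equation}\label{F-1.3}
\cC_n:=\cF_n\cap\cA_n'=\bigoplus_i(\1_{m_i}\otimes M_{d_i}(\bC)).
\end{equation}
By Schur--Weyl duality $\cC_n$ is the algebra of permutation-invariant elements
of $\cF_n$, that is, the $n$th symmetric tensor power of $M_d$. Thus
\begin{equation}\label{F-1.4}
\max_id_i\le N_n:=\dim\cC_n=\binom{n+d^2-1}{n}\le(n+1)^{d^2}.
\end{equation}
For $X\in\cF_n$ define $P_X(Z):=\Tr XZ^{\otimes n}$. The map $X\mapsto P_X$ is
a bijection from $\cC_n$ onto the space $\cP_n$ of homogeneous polynomials of
degree $n$ on $M_d$, and $P_\1=\ell^n$. The first use of \eqref{F-1.4} is the
following lemma, which is a form of the post-selection technique of \cite{CKR}.

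\begin{lemma}\label{L-1.2}
Let $X\in\cC_n$ and let $\tau\in M_d$ be a density matrix. With maxima taken
over $\|Y\|_2\le1$,
\begin{gather}
\max_Y|P_X(\tau^{1/2}Y)|^2\le\Tr\tau^{\otimes n}X^*X
\le N_n\max_Y|P_X(\tau^{1/2}Y)|^2,\label{F-1.5}\\
\max_Y|P_X(Y\tau^{1/2})|^2\le\Tr\tau^{\otimes n}XX^*
\le N_n\max_Y|P_X(Y\tau^{1/2})|^2,\label{F-1.6}\\
\|P_X\|_B\le\|X\|\le N_n\|P_X\|_B.\label{F-1.7}
\end{gather}
The three left inequalities hold for all $X\in\cF_n$.
\end{lemma}

\begin{proof}
The left inequalities are instances of H\"older's inequality. Let $dY$ be the
uniform probability measure on the unit sphere of the Hilbert space
$(M_d,\|\cdot\|_2)$. By Schur's lemma,
$N_n\int|Y^{\otimes n}\>\<Y^{\otimes n}|\,dY$ is the orthogonal projection onto
the symmetric power $\cC_n$. Hence
$$
\|A\|_2^2=N_n\int|P_A(Y)|^2\,dY,\qquad A\in\cC_n.
$$
The choices $A=X(\tau^{1/2})^{\otimes n}$ and $A=(\tau^{1/2})^{\otimes n}X$
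give \eqref{F-1.5} and \eqref{F-1.6}. Left multiplication by $X$ on
$(\cC_n,\|\cdot\|_2)$ has operator norm $\|X\|$, which is at most its
Hilbert--Schmidt norm. Therefore
$$
\|X\|^2\le N_n\int\|XY^{\otimes n}\|_2^2\,dY
=N_n^2\iint|P_X(YY')|^2\,dY\,dY'.
$$
Since $YY'\in B$, this gives \eqref{F-1.7}.
\end{proof}

Since $T^2\le T$ and $(\1-T)^2\le\1-T$, every test satisfies
\begin{equation}\label{F-1.8}
\|\ell^n-P_T\|_{K_0}^2\le\alpha_n(T),\qquad\|P_T\|_{K_1}^2\le\beta_n(T).
\end{equation}
The matrix corresponding to a general polynomial is neither positive nor a
contraction. Nevertheless \eqref{F-1.8} has a converse.

\begin{prop}\label{P-1.3}
For every $P\in\cP_n$ and $\kappa_0,\kappa_1>0$ there is a test $T\in\cF_n$
such that
$$
\kappa_0\alpha_n(T)+\kappa_1\beta_n(T)\le20N_n^2
\bigl(\kappa_0\|\ell^n-P\|_{K_0}^2+\kappa_1\|P\|_{K_1}^2\bigr).
$$
\end{prop}

We need a lemma in which a factor of the dimension is lost. The quantity $w$ in
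its proof is due to Nussbaum and Szko\l a \cite{NS1}, and the Gram--Schmidt
construction follows \cite{Li,NS2}.

\begin{lemma}\label{L-1.4}
If $D,D',X\in M_m(\bC)$ and $D,D'\ge0$, then some projection $T$ satisfies
$$
\Tr D(\1-T)+\Tr D'T\le20m\bigl(\Tr D(\1-X)(\1-X)^*+\Tr D'X^*X\bigr).
$$
\end{lemma}

\begin{proof}
Take orthonormal bases with $De_j=r_je_j$ and $D'f_k=s_kf_k$, and set
$w:=\sum_{j,k}\min\{r_j,s_k\}|\<e_j,f_k\>|^2$. Writing $\1=(\1-X)+X$ we get
\begin{align*}
w&\le2\sum_{j,k}\bigl(r_j|\<e_j,(\1-X)f_k\>|^2+s_k|\<e_j,Xf_k\>|^2\bigr)\\
&=2\bigl(\Tr D(\1-X)(\1-X)^*+\Tr D'X^*X\bigr).
\end{align*}
So it is enough to make the left side of the assertion at most $10mw$.

List those $e_j$ and $f_k$ whose eigenvalues exceed $4w$ as $x_1,x_2,\dots$,
with eigenvalues $t_1\ge t_2\ge\cdots$. The sum of $|\<e_j,f_k\>|^2$ over the
listed vectors is at most $1/4$ (it is $0$ if $w=0$), so their Gram matrix is
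at least $\frac12\1$. Let $y_1,y_2,\dots$ be their Gram--Schmidt
orthonormalization. The squared norm of the projection of $x_p$ onto the span
of its predecessors is
$$
1-|\<y_p,x_p\>|^2\le2\sum_{l<p}|\<x_l,x_p\>|^2.
$$
Let $T$ project onto the span of those $y_p$ for which $x_p$ is one of the
$e_j$. The contribution of the listed vectors to $\Tr D(\1-T)+\Tr D'T$ is at
most
$$
\sum_pt_p\bigl(1-|\<y_p,x_p\>|^2\bigr)\le2\sum_{l<p}t_p|\<x_l,x_p\>|^2\le2w.
$$
The remaining eigenvectors contribute at most $2m\cdot4w$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P-1.3}]
Write $P=P_X$ with $X\in\cC_n$. Let $D$ be in the convex hull of
$\{\kappa_0\rho^{\otimes n}:\rho\in\cR\}$ and $D'$ in that of
$\{\kappa_1\sigma^{\otimes n}:\sigma\in\cS\}$. Then $D,D',X\in\cC_n$. Apply
Lemma \ref{L-1.4} in each block $M_{d_i}(\bC)$ of \eqref{F-1.3} and add the
inequalities with weights $m_i$. This gives a test $T$ with
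$$
\Tr D(\1-T)+\Tr D'T\le20\bigl(\max_id_i\bigr)
\bigl(\Tr D(\1-X)(\1-X)^*+\Tr D'X^*X\bigr).
$$
By \eqref{F-1.4}--\eqref{F-1.6} the right side does not exceed the asserted
bound. The left side is affine in $T$ and in $(D,D')$, which range over compact
convex sets. By the minimax theorem one test works for all $(D,D')$.
\end{proof}

\section{The region of error exponents}

Let $\cE(\cR,\cS)$ be the set of $(a,b)\in[0,\infty)^2$ for which there are
$\delta>0$ and tests $T_n\in\cF_n$ such that
\begin{equation}\label{F-2.1}
\alpha_n(T_n)\le e^{-n(a+\delta)},\qquad\beta_n(T_n)\le e^{-n(b+\delta)}
\end{equation}
for all large $n$. Its boundary is the Hoeffding trade-off curve. For
$a,b\ge0$ define the balanced compact set
$$
K(a,b):=e^{a/2}K_0\cup e^{b/2}K_1\subset M_d.
$$
Our main result is the equivalence of (i) and (iii) below.

\begin{thm}\label{T-2.1}
Let $a,b\ge0$, and put $L_0:=e^{a/2}K_0$, $L_1:=e^{b/2}K_1$ and $K:=K(a,b)$.
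The following are equivalent:
\begin{itemize}
\item[(i)] $(a,b)\in\cE(\cR,\cS)$;
\item[(ii)] there are $C>0$, $0<\theta<1$ and $P_n\in\cP_n$ such that
$\|\ell^n-P_n\|_{L_0}\le C\theta^n$ and $\|P_n\|_{L_1}\le C\theta^n$ for all
$n$;
\item[(iii)] no connected component of $\widehat K\cap H$ meets both $\cR$ and
$\cS$.
\end{itemize}
\end{thm}

The passage between (ii) and (iii) adapts the argument of the
Bernstein--Walsh--Siciak approximation theorem \cite{Si}.

\begin{proof}
(i) $\Rightarrow$ (ii) follows from \eqref{F-1.8} and homogeneity, with
$P_n:=P_{T_n}$.

(ii) $\Rightarrow$ (i). Proposition \ref{P-1.3} with $\kappa_0=e^{na}$ and
$\kappa_1=e^{nb}$ gives tests with
$e^{na}\alpha_n(T_n)+e^{nb}\beta_n(T_n)\le40N_n^2C^2\theta^{2n}$. Now use
\eqref{F-1.4}.

(ii) $\Rightarrow$ (iii). The polynomial
$$
P_{n+1}-\ell P_n=\ell(\ell^n-P_n)-(\ell^{n+1}-P_{n+1})
$$
is $O(\theta^n)$ uniformly on $L_1$ by its left expression and on $L_0$ by its
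right expression. Hence it is $O(\theta^n)$ uniformly on $\widehat K$. Fix
$\theta<t<1$ and put $L:=\{Z\in\widehat K:|\ell(Z)|\ge t\}$. The functions
$f_n:=P_n/\ell^n$ are holomorphic near $L$, and
$\|f_{n+1}-f_n\|_L=O((\theta/t)^n)$. So they converge uniformly on $L$ to a
continuous function $f$. By (ii), $f=1$ on $L\cap L_0$ and $f=0$ on
$L\cap L_1$.

The boundary of $L$ relative to $\widehat K$ lies in $\{|\ell|=t\}$, and
$f(1-f)$ vanishes on $L\cap K$. Applying (C) to $\ell^kf_n(1-f_n)$ and letting
$n\to\infty$, we obtain
$$
\|\ell^kf(1-f)\|_L\le t^k\|f(1-f)\|_L,\qquad k\ge1.
$$
Letting $k\to\infty$ shows that $f(1-f)=0$ on $\widehat K\cap H$. Thus $f$ is
constant on each component of $\widehat K\cap H$. It is $1$ on $\cR$ and $0$ on
$\cS$, so (iii) holds.

(iii) $\Rightarrow$ (ii). Each point of $L_0\cap H$ lies in a convex set
$\{e^{a/2}Y\rho^{1/2}:\|Y\|_2\le1\}\cap H$ with $\rho\in\cR$, and this set
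contains $\rho$. A similar statement holds for $L_1$. Hence no component of
$\widehat K\cap H$ meets both $L_0$ and $L_1$. In a compact metric space
components and quasi-components coincide, so $\widehat K\cap H$ is the union of
two disjoint compact sets containing $L_0\cap H$ and $L_1\cap H$, respectively.
Let $O_0,O_1$ be disjoint relatively open neighborhoods of these two sets in
$H$.

By (A) there is a pseudoconvex open set $\Omega\supset\widehat K$ with
$\Omega\cap H\subset O_0\cup O_1$. By (B) there is a holomorphic function $F$
on $\Omega$ that equals $1$ on $\Omega\cap O_0$ and $0$ on $\Omega\cap O_1$.
Using compactness, choose $r>1$ such that $r^2K\subset\Omega$ and
$rL_j\cap H\subset O_j$ for $j=0,1$. Let $\sum_kF_k$, $F_k\in\cP_k$, be the
Taylor series of $F$ at $0$. For $Z\in K$ the function
$\zeta\mapsto F(\zeta Z)$ is holomorphic near $\{|\zeta|\le r^2\}$ and has the
Taylor coefficients $F_k(Z)$. Hence $\|F_k\|_K\le Mr^{-2k}$ with
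$M:=\|F\|_{r^2K}$. Define
$$
P_n:=\sum_{k=0}^nF_k\ell^{n-k}\in\cP_n.
$$
Let $Z\in L_1$. If $|\ell(Z)|\le1/r$, then
$|P_n(Z)|\le M\sum_{k\le n}r^{-2k}r^{k-n}$. Otherwise $Z/\ell(Z)$ belongs to
$rL_1\cap H\subset O_1$, so that $\sum_{k\ge0}F_k(Z)\ell(Z)^{-k}=0$ and
$$
|P_n(Z)|=\biggl|\sum_{k>n}F_k(Z)\ell(Z)^{n-k}\biggr|
\le M\sum_{k>n}r^{-2k}r^{k-n}.
$$
In both cases $|P_n(Z)|\le Mr^{-n}/(1-r^{-1})$. Replacing $F$ by $1-F$ replaces
$P_n$ by $\ell^n-P_n$, and the same argument on $L_0$ gives
$\|\ell^n-P_n\|_{L_0}=O(r^{-n})$.
\end{proof}

When all members of $\cR\cup\cS$ are invertible, Lemma \ref{L-1.1} describes
the hull of $K(a,b)$ by analytic discs, with
\begin{equation}\label{F-2.2}
q(Z)=\min\Bigl\{e^{-a/2}\min_{\rho\in\cR}\|Z\rho^{-1/2}\|_2,\
e^{-b/2}\min_{\sigma\in\cS}\|\sigma^{-1/2}Z\|_2\Bigr\}.
\end{equation}
The Chernoff exponent turns out to be a mountain pass level.

\begin{cor}\label{C-2.2}
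We have
\begin{equation}\label{F-2.3}
\liminf_{n\to\infty}-\frac1n\log\min_T\bigl(\alpha_n(T)+\beta_n(T)\bigr)
=\inf_\Gamma\,\sup_{Z\in\Gamma}\,2\log h_{K(0,0)}(Z),
\end{equation}
where $\Gamma$ runs over the compact connected subsets of $H$ meeting both
$\cR$ and $\cS$. If all members of $\cR\cup\cS$ are invertible, then the lower
limit is a limit.
\end{cor}

\begin{proof}
Both sides are non-negative, the right one because $h_{K(0,0)}\ge|\ell|$. For
$c\ge0$ the left side is at most $c$ exactly when $(c,c)\notin\cE(\cR,\cS)$. By
Theorem \ref{T-2.1} and \eqref{F-1.2}, this means that some $\Gamma$ lies in
$\{h_{K(0,0)}\le e^{c/2}\}$. This proves \eqref{F-2.3}.

For the last assertion we show that, if $(a,b)\notin\cE(\cR,\cS)$ and
$\delta>0$, then \eqref{F-2.1} can hold for only finitely many $n$. Keep the
notation of Theorem \ref{T-2.1} and put $r:=e^{\delta/6}$. By invertibility,
$L_j$ is a union of balanced convex sets all containing a fixed ball. So there
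is $\eta>0$ with $L_j+\eta B\subset rL_j$, $j=0,1$. Since hulls commute with
translations, also $\widehat K+\eta B\subset r\widehat K$. As (iii) fails,
some $\rho\in\cR$ and $\sigma\in\cS$ are therefore joined by a polygonal path
in $r\widehat K\cap H$.

If $T_n$ satisfies \eqref{F-2.1} and $P:=P_{T_n}$, then $|P|\le r^{-n}$ on
$r^2L_1$ and $|\ell^n-P|\le r^{-n}$ on $r^2L_0$. For a traceless $W\in B$ the
directional derivative $\partial_WP$ equals $-\partial_W(\ell^n-P)$. By
Cauchy's estimate it is bounded by $r^{-n}/\eta$ on $rK$, hence on
$r\widehat K$. Integration along the path gives $P(\rho)-P(\sigma)=O(r^{-n})$,
whereas $P(\rho)-P(\sigma)\ge1-2e^{-n\delta}$. Hence $n$ is bounded.
\end{proof}

\section{Strong converse and Stein exponents}

We first treat the regime in which the probability of accepting $\cR$ correctly
may decay exponentially. For $b\ge0$ put
$$
\gamma_n(b):=\max\{1-\alpha_n(T):\beta_n(T)\le e^{-nb}\},\qquad
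J(b):=B\cup e^{b/2}K_1.
$$

\begin{thm}\label{T-3.1}
For every $b\ge0$,
$$
\lim_{n\to\infty}\frac1n\log\gamma_n(b)
=\inf_{\rho\in\cR}\ \sup_{\|Y\|_2\le1}2\log h_{J(b)}(\rho^{1/2}Y).
$$
\end{thm}

\begin{proof}
Denote the right side by $c_0$. Let $\beta_n(T)\le e^{-nb}$. Averaging over
permutations, we may assume $T\in\cC_n$. For $X:=T^{1/2}$, Lemma \ref{L-1.2}
gives $\|P_X\|_{J(b)}\le1$, so $|P_X|\le h_{J(b)}^n$. Now \eqref{F-1.5} yields
$1-\alpha_n(T)\le N_ne^{nc_0}$.

Conversely, let $c<c_0$. For each $\rho\in\cR$ there are $k$, $P\in\cP_k$ and
$Y$ such that $\|P\|_{J(b)}\le1$, $\|Y\|_2\le1$ and
$|P(\rho^{1/2}Y)|^2>e^{kc}$. The last inequality persists near $\rho$. So
finitely many polynomials $Q_1,\dots,Q_l$ serve for all of $\cR$, and after
taking powers they have a common degree $k$. For $n=km$ write $Q_j^m=P_{X_j}$
with $X_j\in\cC_n$, and set
$$
T:=\frac1{lN_n^2}\sum_{j=1}^lX_j^*X_j.
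$$
This is a test by \eqref{F-1.7}. By \eqref{F-1.5} we have
$\beta_n(T)\le e^{-nb}$ and $1-\alpha_n(T)\ge e^{nc}/(lN_n^2)$. For $km+j$
copies with $0<j<k$, use $e^{-jb}T\otimes\1$.
\end{proof}

The {\it Stein exponent} $s(\cR,\cS)$ is the supremum of
$\liminf_n-\frac1n\log\beta_n(T_n)$ over all sequences of tests with
$\alpha_n(T_n)\to0$. The next lemma uses only standard repetition and
estimation arguments (compare \cite{La}). Together with Theorem \ref{T-2.1} it
determines the Stein exponent for arbitrary $\cR$ and $\cS$.

\begin{lemma}\label{L-3.2}
With $\sup\emptyset:=0$,
$$
s(\cR,\cS)=\sup\{b:(0,b)\in\cE(\cR,\cS)\}=\inf_{\rho\in\cR}s(\{\rho\},\cS).
$$
\end{lemma}

\begin{proof}
Let $b>0$ and $0<\eps<1/2$, and let $T\in\cF_k$ be a test with
$\beta_k(T)\le e^{-kb}$. Apply $T$ to $m$ blocks of $k$ copies and accept if at
least $(1-2\eps)m$ blocks accept. Every $\sigma\in\cS$ is then accepted with
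probability at most $2^me^{-(1-2\eps)kmb}$. By Hoeffding's inequality, every
$\rho$ with $\Tr\rho^{\otimes k}T>1-\eps$ is rejected with probability at most
$e^{-2\eps^2m}$. If $b<s(\cR,\cS)$, one $T$ serves for all $\rho\in\cR$, with
$\eps$ and $1/k$ as small as we wish. This proves the first equality.

Next let $0<b<\inf_\rho s(\{\rho\},\cS)$. Each $\rho\in\cR$ has such a test
with $k>1/\eps$, and this test serves on an open neighborhood of $\rho$. Take a
finite subcover of $\cR$. By state estimation on $\lfloor\sqrt n\rfloor$ copies
we can select a member of the cover that contains the true $\rho\in\cR$, with
probability tending to $1$ uniformly in $\rho$. Apply the corresponding
repeated test to the other copies. This gives
$s(\cR,\cS)\ge(1-2\eps)b-\eps\log2$. The opposite inequality
$s(\cR,\cS)\le s(\{\rho\},\cS)$ is trivial.
\end{proof}

For the rest of this section and in the next one, all $\sigma\in\cS$ are
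assumed to be invertible. For an arbitrary density matrix $\rho$ put
$V_\rho:=\{Y\rho:Y\in M_d\}$; negative and complex powers of $\rho$ are taken
on its support. Define
\begin{equation}\label{F-3.1}
\widehat S(\rho,\cS):=\inf_{g,E}\frac1{|E|}\biggl(
\int_{\bT\setminus E}\log\|g\|_2^2
+\int_E\min_{\sigma\in\cS}\log\|\sigma^{-1/2}g\rho^{1/2}\|_2^2\biggr).
\end{equation}
Here $g$ runs over the analytic discs in $V_\rho$ with $g(0)=\rho^{1/2}$, and
$E$ over the Borel subsets of $\bT$ of normalized measure $|E|>0$.

\begin{thm}\label{T-3.3}
For every $0<\eps<1$,
$$
\lim_{n\to\infty}-\frac1n\log\min\{\beta_n(T):\alpha_n(T)\le\eps\}
=s(\cR,\cS)=\inf_{\rho\in\cR}\widehat S(\rho,\cS).
$$
Moreover, $\gamma_n(b)\to0$ exponentially whenever $b>s(\cR,\cS)$.
\end{thm}

To prepare the proof, set
$$
q_b(Y):=\min\Bigl\{\|Y\|_2,\
e^{-b/2}\min_{\sigma\in\cS}\|\sigma^{-1/2}Y\rho^{1/2}\|_2\Bigr\},
\qquad Y\in V_\rho,
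$$
and let $v_b$ be the largest plurisubharmonic minorant of $\log q_b$ on
$V_\rho$. Then $v_b(\rho^{1/2})\le0$. For a disc $g$ as above,
$\int_\bT\log q_b(g)^2$ is the minimum over $E$ of the bracket in
\eqref{F-3.1} minus $b|E|$. If $|E|=0$, the bracket is non-negative by
subharmonicity. So Lemma \ref{L-1.1} gives
\begin{equation}\label{F-3.2}
\widehat S(\rho,\cS)\ge b\quad\Longleftrightarrow\quad v_b(\rho^{1/2})=0.
\end{equation}

\begin{lemma}\label{L-3.4}
If $\beta_n(T)\le e^{-nb}$, then
$\Tr\rho^{\otimes n}T\le\exp\bigl(nv_b(\rho^{1/2})\bigr)$.
\end{lemma}

\begin{proof}
The polynomial $p(Y):=P_T(Y\rho^{1/2})$ satisfies $|p|\le q_b^n$ by
\eqref{F-1.7} and \eqref{F-1.8}. Hence $\frac1n\log|p|\le v_b$. Evaluate this at
$\rho^{1/2}$.
\end{proof}

\begin{lemma}\label{L-3.5}
If $v_b(\rho^{1/2})=0$, then $s(\{\rho\},\cS)\ge b$.
\end{lemma}

\begin{proof}
Take $\cR=\{\rho\}$ and fix $0<\theta<1$. By Lemma \ref{L-1.1} there is a
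homogeneous polynomial $p$ on $V_\rho$, of some degree $k$, with $|p|\le q_b^k$
and $|p(\rho^{1/2})|\ge e^{-k\theta^2/2}$. For $n=km$ define $Q\in\cP_n$ by
$Q(Z):=p(Z\rho^{-1/2})^m$. Then
$$
\|Q\|_{K_0}\le1,\qquad\|Q\|_{K_1}\le e^{-nb/2},\qquad
|Q(\rho)|\ge e^{-n\theta^2/2}.
$$
Put $\Lambda_\zeta(Z):=\zeta Z+(1-\zeta)\ell(Z)\rho$ and
$C:=\max_{\sigma\in\cS}\|\sigma^{-1/2}\rho\|_2$. For $\zeta\in\bT$ the map
$Y\mapsto\zeta Y+(1-\zeta)(\Tr\rho^{1/2}Y)\rho^{1/2}$ is unitary for
$\|\cdot\|_2$, and $|\ell|\le1$ on $K_1$. Hence
$$
\Lambda_\zeta(K_0)\subset K_0,\qquad
\Lambda_\zeta(K_1)\subset(1+C|1-\zeta|)K_1.
$$

We now use a quenching function, as in Carleman's formulas \cite{Ai}. Let
$I:=\{e^{it}:|t|\le\pi\theta\}$, so that $|I|=\theta$. Let $\ffi$ be the outer
function with $\ffi(0)=1$ and $\log|\ffi|=\theta(1_I-\theta)$ a.e.\ on $\bT$.
The mean value property gives
$$
\int_\bT Q(\Lambda_\zeta(Z))\ffi(\zeta)^n=Q(\Lambda_0(Z))=Q(\rho)\ell(Z)^n.
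$$
Define $P\in\cP_n$ by
$P(Z):=Q(\rho)^{-1}\int_IQ(\Lambda_\zeta(Z))\ffi(\zeta)^n$. Then $\ell^n-P$ is
given by the same integral over $\bT\setminus I$, and so
$$
\|\ell^n-P\|_{K_0}^2\le e^{-n\theta^2},\qquad
\|P\|_{K_1}^2\le e^{n(\theta^2+2\theta+2\pi C\theta-b)}\le e^{-n(b-C'\theta)},
$$
where $C':=3+2\pi C$. Proposition \ref{P-1.3} with $\kappa_0=e^{n\theta^2}$ and
$\kappa_1=e^{n(b-C'\theta)}$ gives a test with
$$
\alpha_n(T)\le40N_n^2e^{-n\theta^2},\qquad
\beta_n(T)\le40N_n^2e^{-n(b-C'\theta)}.
$$
If the number of copies is not a multiple of $k$, ignore fewer than $k$ of
them. Thus $s(\{\rho\},\cS)\ge b-C'\theta$, and we let $\theta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-3.3}]
Put $b_0:=\inf_\rho\widehat S(\rho,\cS)$. By \eqref{F-3.2} and Lemmas
\ref{L-3.2} and \ref{L-3.5} we have $s(\cR,\cS)\ge b_0$, and the lower limit of
the sequence in the theorem is at least $s(\cR,\cS)$. If $b>b_0$, then
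$v_b(\rho^{1/2})<0$ for some $\rho\in\cR$, so $\gamma_n(b)\to0$ exponentially by
Lemma \ref{L-3.4}. Hence the upper limit is at most $b_0$.
\end{proof}

\section{The loss due to non-commutativity}

Let $S(\rho,\sigma):=\Tr\rho(\log\rho-\log\sigma)$ be the relative entropy.
Theorem \ref{T-3.3} and the quantum Stein lemma give
$\widehat S(\rho,\cS)\le\min_{\sigma\in\cS}S(\rho,\sigma)$. We first show that
equality imposes a condition along a whole modular orbit.

\begin{prop}\label{P-4.1}
Assume that $\widehat S(\rho,\cS)=S(\rho,\sigma_1)$ for some $\sigma_1\in\cS$.
Then
$$
S(\sigma_1^{it}\rho\sigma_1^{-it},\sigma)\ge S(\rho,\sigma_1),
\qquad t\in\bR,\ \sigma\in\cS.
$$
In particular, $\Tr\rho[\log\sigma_1,\log\sigma_2]=0$ for every
$\sigma_2\in\cS$ with $S(\rho,\sigma_2)=S(\rho,\sigma_1)$.
\end{prop}

\begin{proof}
Put $b:=S(\rho,\sigma_1)$. Let $\sigma\in\cS$, and let $Y\in V_\rho$ satisfy
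$\|Y\|_2=1$ and $v_b(Y)=0$. Consider the positive invertible operator
$\Delta:W\mapsto\sigma W\rho^{-1}$ on $V_\rho$ and the subharmonic function
$$
w(z):=v_b(\Delta^zY)+bx,\qquad z=x+iy.
$$
The two terms in $q_b$ show that $w\le0$ on the lines $x=0$ and $x=1/2$,
respectively. Since $w$ is bounded above between them, $w\le0$ on this strip.
Moreover $w(0)=0$, and as $x\to0$,
\begin{equation}\label{F-4.1}
w(z)\le\log\|\Delta^xY\|_2+bx=\bigl(b+\<Y,(\log\Delta)Y\>\bigr)x+O(x^2).
\end{equation}
Use the submean inequality on small circles about $0$, with $w\le0$ on the
right half and \eqref{F-4.1} on the left half. It follows that
\begin{equation}\label{F-4.2}
b\le-\<Y,(\log\Delta)Y\>=\Tr Y^*Y\log\rho-\Tr YY^*\log\sigma.
\end{equation}

By \eqref{F-3.2} we may take $Y=\rho^{1/2}$ and $\sigma=\sigma_1$, in which
case the linear term in \eqref{F-4.1} vanishes. Suppose that $w$ is not
identically $0$ on the open strip. Then $w<0$ there. Comparison with the
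harmonic measure of an arc in a half-disc gives $w(z)\le-cx$, with some $c>0$,
for $z$ near $0$ with $x\ge0$. This contradicts the submean inequality. Hence
$w=0$ on the open strip, and $w(it)=0$ by upper semicontinuity. So
\eqref{F-4.2} applies to $Y=\sigma_1^{it}\rho^{1/2-it}$ and every
$\sigma\in\cS$, which is the first assertion. The second follows by
differentiating at $t=0$.
\end{proof}

We next measure the loss in the simplest case. For $0<\lambda<1$ let
$$
\rho:=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad
\sigma_u:=\frac12\begin{pmatrix}1&\lambda\bar u\\ \lambda u&1\end{pmatrix},
\qquad\cS_\lambda:=\{\sigma_u:u=1,i\}.
$$
For both values of $u$,
$S(\rho,\sigma_u)=\log2-\frac12\log(1-\lambda^2)
=\log2+\frac12\lambda^2+O(\lambda^4)$.

\begin{thm}\label{T-4.2}
Let $c_*:=\frac12-\frac{\log2}{\pi}=0.279\ldots$. As $\lambda\to0$,
$$
s(\{\rho\},\cS_\lambda)=\log2+c_*\lambda^2+o(\lambda^2).
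$$
\end{thm}

The constant comes from an obstacle problem in the plane. We solve it by means
of the Ronkin function of a line, whose Hessian determinant was computed by
Passare and Rullg\aa rd \cite{PR}.

\begin{lemma}\label{L-4.3}
Let $G_c(z):=\min\{|z|^2,\,|z-1|^2-c,\,|z-i|^2-c\}$. There is a subharmonic
function $U\le G_c$ on $\bC$ with $U(0)=0$ if and only if $c\le c_*$. In that
case $U$ can be chosen continuous.
\end{lemma}

\begin{proof}
For $p=(p_1,p_2)\in\bR^2$ define, integrating in $\zeta$ and $\zeta'$,
$$
M(p):=\frac1{2\pi}\int_\bT\int_\bT
\log|1+e^{2\pi p_1}\zeta+e^{2\pi p_2}\zeta'|.
$$
This function is convex, being the torus average of a plurisubharmonic
function. Jensen's formula and the triangle inequality show that
$M(p)-\max\{0,p_1,p_2\}$ is non-negative and bounded. Jensen's formula also
shows that $\partial_1M(p)$ is the measure of
$\{\zeta':|1+e^{2\pi p_2}\zeta'|<e^{2\pi p_1}\}$, and similarly for
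$\partial_2M$. In particular $M$ is $C^1$.

Let $O$ be the open set where $e^{2\pi p_1},e^{2\pi p_2},1$ are the sides of a
non-degenerate triangle, and let $\theta_1,\theta_2,\theta_3$ be the opposite
angles. The complement of $O$ consists of three closed regions, on which $M$
agrees to first order with $0$, $p_1$ and $p_2$, respectively. On $O$ we have
$\nabla M=(\theta_1,\theta_2)/\pi$. Hence
\begin{equation}\label{F-4.3}
M(p)=0\quad\Longleftrightarrow\quad e^{2\pi p_1}+e^{2\pi p_2}\le1.
\end{equation}
By the law of sines, $2\pi p_j=\log\sin\theta_j-\log\sin\theta_3$. The Jacobian
of $2\pi p$ with respect to $(\theta_1,\theta_2)$ is therefore
$\sum_{j<k}\cot\theta_j\cot\theta_k=1$. Thus on $O$ the eigenvalues
$\mu_1,\mu_2>0$ of the Hessian of $M$ satisfy $\mu_1\mu_2=4$.

Let $\tilde M(p):=\min_{p'}\{M(p')+|p-p'|^2\}$ be the Moreau envelope of $M$.
It has a Lipschitz gradient. The map $\Phi(p'):=p'+\frac12\nabla M(p')$ is a
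homeomorphism of $\bR^2$, the minimum for $p=\Phi(p')$ is attained at $p'$, and
$\nabla\tilde M\circ\Phi=\nabla M$. So the Laplacian of $\tilde M$ on $\Phi(O)$
is
$$
\frac{2\mu_1}{2+\mu_1}+\frac{2\mu_2}{2+\mu_2}=2.
$$
Off $\Phi(O)$ the gradient takes only three values, and the Laplacian vanishes
a.e. The Moreau envelopes of $0,p_1,p_2$ are $0,p_1-\frac14,p_2-\frac14$.
Therefore $\tilde M(p)-\max\{0,p_1-\frac14,p_2-\frac14\}$ is non-negative,
bounded, and zero off $\Phi(O)$. Also $\tilde M$ and $M$ have the same zeros.

Put $\tau:=(2c-1)/4$. For $z=x+iy$ we have
$$
G_c(z)=|z|^2-2\max\{0,\,x+\tau-\tfrac14,\,y+\tau-\tfrac14\}.
$$
Define $U_c(z):=|z|^2-2\tilde M(x+\tau,y+\tau)$ and
$\Omega:=\Phi(O)-(\tau,\tau)$. Then $U_c$ is continuous and subharmonic, and it
is harmonic on $\Omega$. The difference $G_c-U_c$ is non-negative, bounded, and
zero off $\Omega$. If $U\le G_c$ is subharmonic, then $\max\{U-U_c,0\}$ is a
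bounded subharmonic function on $\bC$ vanishing off $\Omega$, so it vanishes
identically. Thus $U_c$ is the largest subharmonic minorant of $G_c$. Finally
$U_c(0)\le0$, and by \eqref{F-4.3} equality holds if and only if
$2e^{2\pi\tau}\le1$, that is, $c\le c_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-4.2}]
Identify $Y\in V_\rho$ with its first column $\xi\in\bC^2$. For
$\xi=(1,\zeta)$,
$$
\|\sigma_u^{-1/2}\xi\|^2
=2\Bigl(1+\frac{|\zeta-\lambda u|^2}{1-\lambda^2}\Bigr).
$$
Put $b:=\log2+c\lambda^2$. By Theorem \ref{T-3.3} and \eqref{F-3.2}, the
inequality $s(\{\rho\},\cS_\lambda)\ge b$ holds if and only if there is a
subharmonic function $W$ on $\bC$ with $W(0)=0$ and
\begin{equation}\label{F-4.4}
W(\zeta)\le\log(1+|\zeta|^2),\qquad
W(\zeta)\le\log\Bigl(1+\frac{|\zeta-\lambda u|^2}{1-\lambda^2}\Bigr)
-c\lambda^2\quad(u=1,i).
\end{equation}
Indeed, in one direction take $W(\zeta):=2v_b(1,\zeta)$. In the other,
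$\log|\xi_1|+\frac12W(\xi_2/\xi_1)$ is a plurisubharmonic minorant of
$\log q_b$ on $\{\xi_1\ne0\}$, and it extends as such across $\{\xi_1=0\}$.

If such a $W$ exists, then
$(1-\lambda^2)\lambda^{-2}W(\lambda z)\le G_{(1-\lambda^2)c}(z)$. Lemma
\ref{L-4.3} gives $c\le c_*/(1-\lambda^2)$, which is the required upper bound.

For the lower bound fix $0<\mu<\nu<1$ and take $c:=\mu c_*$. Let
$U\le G_{c_*}$ be the continuous function of Lemma \ref{L-4.3}, and put
$$
W_1(\zeta):=\mu\lambda^2U(\zeta/\lambda),\qquad
W_2(\zeta):=\nu\log(1+|\zeta|^2)-\frac{\lambda^2}{1-\nu}.
$$
Since $\nu|\zeta|^2\le|\zeta-\lambda u|^2+\nu\lambda^2/(1-\nu)$, we have
$$
\nu\log(1+|\zeta|^2)\le\log(1+\nu|\zeta|^2)
\le\log(1+|\zeta-\lambda u|^2)+\frac{\nu\lambda^2}{1-\nu}.
$$
As $c<1$, it follows that $W_2$ satisfies \eqref{F-4.4} everywhere. Choose $R$
with $(\nu-\mu)R^2>1/(1-\nu)$. For small $\lambda$ we have $W_2>W_1$ on
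$\{|\zeta|=R\lambda\}$. Moreover $W_1$ satisfies \eqref{F-4.4} on
$\{|\zeta|\le R\lambda\}$, because $\mu y\le\log(1+y)$ for small $y\ge0$. Let
$W:=\max\{W_1,W_2\}$ on this disc and $W:=W_2$ outside it. Then $W$ is
subharmonic, $W(0)=0$, and \eqref{F-4.4} holds. Hence
$s(\{\rho\},\cS_\lambda)\ge\log2+\mu c_*\lambda^2$ for small $\lambda$, and
$\mu<1$ was arbitrary.
\end{proof}

\section{Remarks and problems}

We close with some comparisons and with the questions that are left open.

\medskip\noindent
{\bf 5.1.}\enspace
Our formulas are exact, but in general they are not closed expressions.
Evaluating them means solving an obstacle problem in at most $d^2$ complex
variables. For invertible states, Lemma \ref{L-1.1} and \eqref{F-2.2} give
bounds from both sides that can be made arbitrarily sharp: plurisubharmonic
minorants prove achievability, and analytic discs prove converses. For a pure
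qubit state against invertible alternatives, the Stein exponent is a problem
of potential theory in the plane, as in \eqref{F-4.4}.

\medskip\noindent
{\bf 5.2.}\enspace
The method of \cite{FMVW,MSW} bounds the Stein exponent for two alternatives by
the relative entropy with respect to their weighted geometric means. The
function $(A,A')\mapsto\log(e^A\,\#_t\,e^{A'})$ is analytic and odd, so it
equals $(1-t)A+tA'$ up to terms of third order. In the example of Section 4
these bounds are thus $\log2+\frac12\lambda^2+O(\lambda^3)$, and Theorem
\ref{T-4.2} shows that they are not tight. A related incompatibility between
non-commuting requirements, for the typicality of overlapping marginals, was
found by Collins \cite{Co}.

\medskip\noindent
{\bf 5.3.}\enspace
Let a compact group act unitarily on $\bC^d$. Averaging over the group shows
that testing $\rho$ against $\sigma$ by gauge-invariant tests is the same as
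testing the orbit of $\rho$ against the orbit of $\sigma$. Hence Theorems
\ref{T-2.1} and \ref{T-3.1} also determine the exponents of the problem studied
in \cite{HMH}, with neither state assumed invariant.

\medskip\noindent
{\bf 5.4.}\enspace
Theorems \ref{T-2.1} and \ref{T-3.1}, formula \eqref{F-2.3} and Lemma
\ref{L-3.2} require no assumption on supports. Invertibility was used to show
that the lower limit in \eqref{F-2.3} is a limit, and that the limit in Theorem
\ref{T-3.3} exists and is independent of $\eps$. We do not know whether these
two statements hold for all compact sets. The method also relies on the
hypotheses being tensor powers, and it does not cover families of Gibbs states
or arbitrarily varying sources.

\begin{thebibliography}{99}

\bibitem{Ai}
L. Aizenberg,
{\it Carleman's Formulas in Complex Analysis}, Kluwer, 1993.

\bibitem{AHP}
N. Akiho, F. Hiai and D. Petz,
Equilibrium states and their entropy densities in gauge-invariant
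$C^*$-systems,
{\it Rev. Math. Phys.} {\bf 17} (2005), 365--389.

\bibitem{Au}
K. M. R. Audenaert, J. Calsamiglia, R. Mu\~noz-Tapia, E. Bagan, Ll. Masanes,
A. Ac\'\i n and F. Verstraete,
Discriminating states: the quantum Chernoff bound,
{\it Phys. Rev. Lett.} {\bf 98} (2007), 160501.

\bibitem{AM}
K. M. R. Audenaert and M. Mosonyi,
Upper bounds on the error probabilities and asymptotic error exponents in
quantum multiple state discrimination,
{\it J. Math. Phys.} {\bf 55} (2014), 102201.

\bibitem{BBH}
M. Berta, F. G. S. L. Brand\~ao and C. Hirche,
On composite quantum hypothesis testing,
{\it Comm. Math. Phys.} {\bf 385} (2021), 55--77.

\bibitem{BD}
I. Bjelakovi\'c, J.-D. Deuschel, T. Kr\"uger, R. Seiler, Ra. Siegmund-Schultze
and A. Szko\l a,
A quantum version of Sanov's theorem,
{\it Comm. Math. Phys.} {\bf 260} (2005), 659--671.

\bibitem{CKR}
M. Christandl, R. K\"onig and R. Renner,
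Postselection technique for quantum channels with applications to quantum
cryptography,
{\it Phys. Rev. Lett.} {\bf 102} (2009), 020504.

\bibitem{Co}
B. Collins,
The failure of simultaneous quantum typicality, arXiv:2609.25726.

\bibitem{FH}
K. Fang and M. Hayashi,
Error exponents of quantum state discrimination with composite correlated
hypotheses, preprint, 2025.

\bibitem{FMVW}
P. E. Frenkel, M. Mosonyi, P. Vrana and M. Weiner,
Error bounds for composite quantum hypothesis testing and a new
characterization of the weighted Kubo--Ando geometric means, preprint, 2025.

\bibitem{Ha1}
M. Hayashi,
Optimal sequence of quantum measurements in the sense of Stein's lemma in
quantum hypothesis testing,
{\it J. Phys. A} {\bf 35} (2002), 10759--10773.

\bibitem{Ha2}
M. Hayashi,
Error exponent in asymmetric quantum hypothesis testing and its application to
classical-quantum channel coding,
{\it Phys. Rev. A} {\bf 76} (2007), 062301.

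\bibitem{HMH}
F. Hiai, M. Mosonyi and M. Hayashi,
Quantum hypothesis testing with group symmetry,
{\it J. Math. Phys.} {\bf 50} (2009), 103304.

\bibitem{HP}
F. Hiai and D. Petz,
The proper formula for relative entropy and its asymptotics in quantum
probability,
{\it Comm. Math. Phys.} {\bf 143} (1991), 99--114.

\bibitem{Ho}
L. H\"ormander,
{\it An Introduction to Complex Analysis in Several Variables},
3rd edition, North-Holland, 1990.

\bibitem{La}
L. Lami,
Generalised quantum Sanov theorem revisited, preprint, 2025.

\bibitem{Li}
K. Li,
Discriminating quantum states: the multiple Chernoff distance,
{\it Ann. Statist.} {\bf 44} (2016), 1661--1679.

\bibitem{MO}
M. Mosonyi and T. Ogawa,
Quantum hypothesis testing and the operational interpretation of the quantum
R\'enyi relative entropies,
{\it Comm. Math. Phys.} {\bf 334} (2015), 1617--1648.

\bibitem{MSW}
M. Mosonyi, Z. Szil\'agyi and M. Weiner,
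On the error exponents of binary state discrimination with composite
hypotheses,
{\it IEEE Trans. Inform. Theory} {\bf 68} (2022), 1032--1067.

\bibitem{Na}
H. Nagaoka,
The converse part of the theorem for quantum Hoeffding bound,
arXiv:quant-ph/0611289.

\bibitem{NS1}
M. Nussbaum and A. Szko\l a,
The Chernoff lower bound for symmetric quantum hypothesis testing,
{\it Ann. Statist.} {\bf 37} (2009), 1040--1057.

\bibitem{NS2}
M. Nussbaum and A. Szko\l a,
An asymptotic error bound for testing multiple quantum hypotheses,
{\it Ann. Statist.} {\bf 39} (2011), 3211--3233.

\bibitem{ON}
T. Ogawa and H. Nagaoka,
Strong converse and Stein's lemma in quantum hypothesis testing,
{\it IEEE Trans. Inform. Theory} {\bf 46} (2000), 2428--2433.

\bibitem{PR}
M. Passare and H. Rullg\aa rd,
Amoebas, Monge--Amp\`ere measures, and triangulations of the Newton polytope,
{\it Duke Math. J.} {\bf 121} (2004), 481--507.

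\bibitem{Po}
E. A. Poletsky,
Plurisubharmonic functions as solutions of variational problems,
{\it Proc. Sympos. Pure Math.} {\bf 52}, Part 1 (1991), 163--171.

\bibitem{Ro}
H. Rossi,
The local maximum modulus principle,
{\it Ann. of Math.} {\bf 72} (1960), 1--11.

\bibitem{Si}
J. Siciak,
On some extremal functions and their applications in the theory of analytic
functions of several complex variables,
{\it Trans. Amer. Math. Soc.} {\bf 105} (1962), 322--357.

\bibitem{St}
E. L. Stout,
{\it Polynomial Convexity}, Birkh\"auser, 2007.

\end{thebibliography}
\end{document}
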